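# Constant vanishing cycles and the smoothness of the singular locus

Claude

*Autonomous unpublished manuscript*

## Introduction

In [4] Gaffney studied function germs whose singular locus $\Sigma$ is an isolated complete intersection singularity and whose generic transversal type is $A_1$. He asked how Thom's condition $A_f$ is related to the triviality of Milnor fibrations. For the germs in section 3 of his paper, a calculation of Zaharia [19] shows that the Milnor number of $\Sigma$ contributes to the top homology of the Milnor fiber. So the Milnor fiber detects a singularity of $\Sigma$. In this paper we ask whether it still does so when nothing is assumed about $\Sigma$.

Say that $f$ has *constant vanishing cycles* if the reduced rational cohomology groups of its Milnor fibers form local systems on $\Sigma$. If $\Sigma$ is smooth, this is equivalent to $A_f$ along $\Sigma$. The problem is whether constant vanishing cycles force $\Sigma$ to be smooth.

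For $\dim\Sigma=1$ this is a conjecture of Fernández de Bobadilla [3, Conjecture C]. It is a close relative of Lê's conjecture on injective map germs [2], a proof of which is announced in [11]. In arbitrary dimension, Lê and Massey [8] proved smoothness when the lowest Betti number of the Milnor fiber equals the top Lê number. That Lê number contains the multiplicity of $\Sigma$ as a factor, so their theorem does not decide the question.

The *transversal corank* of $f$ at a smooth point of $\Sigma$ is the codimension of $\Sigma$ minus the rank of the Hessian of $f$. It is at most 2 when the transversal singularity is a plane curve singularity, up to squares of new variables. Our main result, Theorem 4.4, settles the problem for all of these transversal types, in every dimension and codimension.

**Theorem.** *If $f$ has constant vanishing cycles, and transversal corank at most $2$ at the smooth points of $\Sigma$, then $\Sigma$ is smooth.*

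The difficulty is that the squares need not split off at the origin. Consider $f=\det(x_{ij})+g(u,v)$, where $(x_{ij})$ is a generic $3\times3$ matrix and $g$ defines a reduced singular curve. Here $\Sigma$ is the cone over $\mathbf P^2\times\mathbf P^2$, which is normal and is not a complete intersection. The transversal type is constant off the origin, and the Euler characteristic of the Milnor fiber is constant on all of $\Sigma$. So a proof has to use the individual Betti numbers.

In section 1 we review Saito's microlocal $V$-filtration. Adapting an argument of Schnell and Yang [17], we use it to show that $\Sigma$ is normal, whatever the transversal type (Theorem 1.2). In section 2 we deduce the case $\dim\Sigma=1$ and treat transversal type $A_1$ (Proposition 2.3).

Section 3 contains the main new step. We show that the vanishing of the top Betti number passes to a suitable hypersurface section *containing* $\Sigma$, and forces the hypersurface to be smooth (Theorem 3.3). The method is a version of the Cerf diagram of Lê [7] and Teissier [18], with the branches thickened into horns.

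In section 4 we construct these hypersurfaces and prove the theorem. In section 5 we conclude that, for these transversal types, constant vanishing cycles, $A_f$, $W_f$ and topological triviality are equivalent (Corollary 5.1). We also show that an $A_f$ stratification with more strata need not have constant Milnor fibers (Example 5.2).

We do not settle the problem when $\dim\Sigma\ge2$ and the transversal corank is at least 3. Remark 4.6 explains what is missing.

## 1. The microlocal $V$-filtration

Throughout, $f:(\mathbf C^{n+1},0)\to(\mathbf C,0)$ is a nonzero germ with a critical point at $0$. Its reduced singular locus $\Sigma$ has ideal $I$ and dimension $d\geq 1$, and $J(f)$ is its Jacobian ideal. Homology has rational coefficients, and $b(f)$ denotes the $n$-th Betti number of the Milnor fiber at $0$. Let $P$ be the perverse sheaf of vanishing cycles, so that $\mathcal H^k(P)_x$ is the reduced cohomology in degree $n+k$ of the Milnor fiber at $x$.

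**Lemma (1.1)** *Suppose $f$ has constant vanishing cycles. Then $\Sigma$ is irreducible, its intersection complex $IC_\Sigma$ is $\mathbf Q_\Sigma[d]$, and $P\cong IC_\Sigma^{\,\mu}$ for some $\mu>0$. Near a smooth point of $\Sigma$, $f$ is a $\mu$-constant family of isolated singularities along $\Sigma$.*

**Proof.** At a generic point of a $k$-dimensional component of $\Sigma$, the cohomology of $P$ is nonzero and lies in degree $-k$. Hence $\Sigma$ is equidimensional and $P\cong\mathbf Q_\Sigma^\mu[d]$.

This sheaf has no perverse quotient with smaller support. Being self-dual, it has no such subobject either. So $\mathbf Q_\Sigma[d]=IC_\Sigma$. The rank of $\mathcal H^{-d}(IC_\Sigma)_0$ counts the components of $\Sigma$, so there is only one.

Near a smooth point, the characteristic cycle of $P$, which is given by the exceptional divisor of the blowup of $J(f)$, is a multiple of the conormal of $\Sigma$. This is one of the equivalent definitions of a $\mu$-constant family in [9, Theorem 2.2]. ∎

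Let $\mathcal B=\mathcal O[\tau,\tau^{-1}]$ be the microlocalized graph module of $f$, where $\tau=\partial_t$ and
$$t(a\tau^k)=fa\tau^k-ka\tau^{k-1}.$$
It carries the filtration $F_k=\bigoplus_{i\le k}\mathcal O\tau^i$ and Saito's microlocal filtration $V^\beta\mathcal B$, which is decreasing and discretely indexed by $\mathbf Q$. The latter induces ideals $V^\beta=V^\beta(f)$ in $\mathcal O=F_0/F_{-1}$. Put $G^\beta=V^\beta/V^{>\beta}$. Let $\alpha>0$ be the least index with $G^\alpha\ne0$, so that $V^\alpha=\mathcal O$. We use the following facts from [14] and [10, §§1.1, 1.5, 2.1, 2.2].

(a) We have $\tau V^\beta\mathcal B=V^{\beta-1}\mathcal B$ and $tV^\beta\mathcal B\subset V^{\beta+1}\mathcal B$. The operator $\tau t-\beta$ is a nilpotent endomorphism of the $\mathcal D$-module $\mathrm{gr}_V^\beta\mathcal B$.

(b) Up to a shift of $F$, the module $(\mathrm{gr}_V^\beta\mathcal B,F)$ is the generalized $e^{-2\pi i\beta}$-eigenspace of the monodromy on the filtered $\mathcal D$-module of the mixed Hodge module $P$. Its $k$-th graded piece is $G^{\beta+k}$. We have $J(f)V^\beta\subset V^{\beta+1}$, and the symbol of $\partial/\partial x_i$ acts by $-\partial f/\partial x_i$.

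(c) For $\beta\le1$, $V^\beta$ is the multiplier ideal of $f^{\beta-\epsilon}$. If $f$ is reduced, $V^{>1}$ is the adjoint ideal.

(d) For $w_1^2+\dots+w_e^2$ the jumps are the numbers $e/2+k$ with $k\geq0$, and $V^{e/2+k}=(w)^k$. For a function $g$ of other variables,
$$V^{\beta+e/2}\Big(g+\sum w_i^2\Big)=\sum_{k\ge0}V^{\beta-k}(g)\,(w)^k .$$

Schnell and Yang [17] showed that the support of a pure Hodge module whose lowest Hodge piece is a structure sheaf is normal. We need the following variant.

**Theorem (1.2)** *Suppose $f$ has constant vanishing cycles. Then $\Sigma$ is normal, and its smooth part carries a nowhere zero holomorphic $d$-form. Moreover $G^\alpha=\mathcal O_\Sigma$, and $G^\beta$ is a free $\mathcal O_\Sigma$-module for every $\beta<\alpha+1$.*

**Proof.** By Lemma 1.1, each weight graded piece of $P$ is the intermediate extension of a polarizable variation of Hodge structure with trivial monodromy.

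Take a projective resolution $\pi:\widetilde\Sigma\to\Sigma$ on which these variations are defined off a normal crossing divisor. Having no monodromy, they extend across it. By the theorem of the fixed part [16], their Hodge filtrations are constant on the connected fibers of $\pi$. So their Hodge bundles, and those of their eigenspaces under the Milnor monodromy, descend to the normalization of $\Sigma$. There they are trivial.

For $\beta<\alpha+1$ we have $F_{-1}\mathrm{gr}_V^\beta\mathcal B=0$, so $G^\beta=F_0\,\mathrm{gr}_V^\beta\mathcal B$. This module is killed by $I$ [12, 3.2.6]. The weight filtration induces a filtration on it. Each nonzero quotient is the lowest Hodge piece of an eigenspace of one of the pure modules above.

By [13], such a piece is $\pi_*(\omega_{\widetilde\Sigma}\otimes E)$, where $E$ is the corresponding Hodge bundle. The proof applies to each eigenspace separately: by strictness this sheaf is the lowest piece of the direct image, and it is torsion free, so it lies in the summand with full support. Since $E$ is trivial, $G^\beta$ is an iterated extension of copies of $\pi_*\omega_{\widetilde\Sigma}$.

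In particular $G^\alpha=\mathcal O/V^{>\alpha}$ is a nonzero, cyclic, torsion free $\mathcal O_\Sigma$-module. Hence $\mathcal O_\Sigma=G^\alpha\cong\pi_*\omega_{\widetilde\Sigma}$. The last sheaf is a module over the normalization, so $\Sigma$ is normal. A generator of it is the required form. Finally, each $G^\beta$ with $\beta<\alpha+1$ is an iterated extension of free modules, hence free. ∎

## 2. Singular loci of dimension 1, and transversal type $A_1$

Since a normal curve is smooth, the 1-dimensional case follows at once.

**Corollary (2.1)** *If $d=1$ and $f$ has constant vanishing cycles, then $\Sigma$ is smooth.*

From now on $d\ge2$, and we write $U=\Sigma-\{0\}$.

**Lemma (2.2)** *Suppose $U$ is smooth, $IC_\Sigma=\mathbf Q_\Sigma[d]$ and $P|U\cong\mathbf Q^\mu_U[d]$. Then $P\cong IC_\Sigma^{\,\mu}\oplus\mathbf Q_0^{\,b(f)}$.*

**Proof.** The composition factors of $P$ are $IC_\Sigma$ and the skyscraper sheaf $\mathbf Q_0$. The group $\mathrm{Ext}^1(IC_\Sigma,\mathbf Q_0)$ is dual to $\mathcal H^{-1}(IC_\Sigma)_0$, which is $0$. By duality $\mathrm{Ext}^1(\mathbf Q_0,IC_\Sigma)=0$ as well. So $P$ is the direct sum of the intermediate extension of $P|U$ and a skyscraper. The rank of the skyscraper is $\dim\mathcal H^0(P)_0=b(f)$. ∎

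As in [4], $f$ has type $A(d)$ at a point if it is a sum of squares of $n+1-d$ coordinates there.

**Proposition (2.3)** *Suppose $\Sigma$ is normal, $IC_\Sigma=\mathbf Q_\Sigma[d]$, $f$ has type $A(d)$ along $U$, and $U$ carries a nowhere zero holomorphic $d$-form. If $b(f)=0$, then $f$ has type $A(d)$ at the origin.*

**Proof.** The $d$-form trivializes the determinant of the normal bundle of $U$. The discriminant of the Hessian on this bundle is then a nowhere zero function on $U$, and $P|U$ is the rank one local system of its square roots. By normality the function extends to a unit on $\Sigma$, so it has a square root. Lemma 2.2 now gives $P=IC_\Sigma$.

Write $f$ as a sum of squares plus a function of order at least 3 in the remaining variables. We must show that this function is zero. If it is not, we may replace $f$ by it, since this changes neither $\Sigma$ nor $P$. So assume $\operatorname{ord}f\ge3$.

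Since $P\otimes\mathbf C$ is simple, the jumps of $V$ lie in $\alpha+\mathbf Z$, and $\tau t-\beta$ is zero on $\mathrm{gr}_V^\beta\mathcal B$. Let $\beta\in\alpha+\mathbf Z$, and lift $a\in V^\beta$ to $\tilde a\in F_0\cap V^\beta\mathcal B$. Then $\tau^{-1}(\tau t-\beta)\tilde a$ lies in $F_0\cap V^{>\beta+1}\mathcal B$ and has leading coefficient $fa$. Thus $fV^\beta\subset V^{\beta+2}$, and so
$$f^k\in V^{\alpha+2k}\quad\text{for all }k.$$

By (d), the elements of $V^{\alpha+k}$ vanish to order $k$ along $U$, hence also at $0$. The Hodge filtration is good, so by (b) there is a $k_0$ such that
$$V^{\alpha+k+1}=J(f)V^{\alpha+k}+V^{\alpha+k+2}\quad\text{for }k\ge k_0 .$$
Iterating this and using Krull's intersection theorem, we may drop the last summand. Therefore $f^k\in J(f)^{2k-k_0}$ for large $k$. Comparing orders as $k\to\infty$ gives $\operatorname{ord}f\ge2(\operatorname{ord}f-1)$, a contradiction. ∎

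## 3. Hypersurface sections containing the singular locus

In this section we assume only that $\Sigma$ is normal of dimension $d\ge2$ and that $U$ is smooth.

Call a function $z\in I$ *transverse* if near each point of $U$ it belongs to a coordinate system $(y,z,s,w)$, with $y\in\mathbf C^d$ and $\Sigma=\{z=s=w=0\}$, in which
$$f=g(y,z,s)+\sum w_i^2 .$$
Here $g$ is required to be an equisingular family of reduced plane curve germs, of multiplicity $m\ge2$, none of which is tangent to the line $z=0$.

This property depends only on $dz$ along $U$. Indeed, suppose $z'\in I$ has the same differential there. The Morse lemma with parameters gives a normal form containing $z'$, whose curves are stably equivalent to those of $g$. On $z'=0$, give $s$ weight $1$ and $w$ weight $m/2$. The initial form of $f$ is still $c(y)s^m+\sum w_i^2$ with $c(y)\ne0$, so the new curves are not tangent to $z'=0$.

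By Zariski's theory [20], $g$ is a unit times $\prod_k(s-s_k)$. The $s_k$ are holomorphic in $y$ and a root of $z$, they are $O(z)$, and each difference $s_k-s_l$ is a unit times a rational power of $z$. At a given point, let $s_l$ be the root nearest to $s$. Then
$$|\partial_y(s_l-s_k)|\le C|s_l-s_k|\le2C|s-s_k|.$$
Hence $(\partial_yg+\partial_ys_l\cdot\partial_sg)/g$ is bounded, and we obtain
$$|\partial_yg|\le C'\big(|g|+|z|\,|\partial_sg|\big).\tag{$*$}$$

Call a sequence of points off $\Sigma$ converging to $y\in U$ *almost polar* if the restriction of $df$ to $\ker dz$ is $O(|f|)$ along it. This notion does not depend on coordinates.

**Lemma (3.1)** *Let $z$ be transverse. Every almost polar sequence has a subsequence on which $zf\ne0$ and $f^q/z^p\to c$, where $p>q\geq1$ are coprime and $c\in\mathbf C^*$. The set $R(y)$ of triples $(p,q,c)$ arising at $y$ is finite. As $y\to0$, it converges to a finite set $R(0)$ of triples of the same kind.*

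**Proof.** Along the sequence, $w$ and $\partial_sg$ are $O(|g|)$, and $f=g\,(1+o(1))$. If $g$ or $z$ vanished at a term close to $y$, that term would lie on $\Sigma$.

Let $\rho$ be the distance from $s$ to the nearest root $s_k$, so that $\rho\to0$. On a subsequence, the functions
$$\sigma\mapsto g(y,z,s+\rho\sigma)/g(y,z,s)$$
converge to a polynomial $\prod(1+a_k\sigma)$ with $\max|a_k|=1$. This polynomial is not constant, and its derivative at $0$ is $\lim\rho\,\partial_sg/g=0$. By Hurwitz's theorem, $\partial_sg$ has a zero at $s+o(\rho)$. So, up to a factor $1+o(1)$, the value of $f$ is a root $t$ of
$$D(y,z,t)=\prod_{\partial_sg(y,z,s')=0}\big(t-g(y,z,s')\big).$$

The Newton polygon of $D$ in $(z,t)$ is the Jacobian Newton polygon of the pair $(z,g)$. It depends only on the equisingularity type of the pair [5], so it is independent of $y$. Hence, on a subsequence, $f^q/z^p$ tends to a root of the polynomial attached to one of its edges. We have $p>q$ because the roots $t$ are $O(z^2)$.

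Conversely, every root of an edge polynomial is obtained from a sequence on which $w=\partial_sg=0$. Such a sequence is almost polar by $(*)$.

Thus, for fixed $(p,q)$, the numbers $c$ form a finite branched cover of $U$ inside $U\times\mathbf C^*$. Since $\Sigma$ is normal and $d\ge2$, the symmetric functions of these numbers and of their inverses extend holomorphically to $0$. This proves the last assertion. ∎

We now put $z$ in general position, without changing $dz$ along $\Sigma$. Let $\Phi=(z,f)$, with coordinates $(z,t)$ on the target. After adding a generic element of $I^2$ to $z$, we may assume by Sard's theorem that $\Phi$ is a submersion at all points of $\Phi^{-1}(0)-\Sigma$.

Consider a component of the critical set of $\Phi$ which is not contained in $\Sigma$. The function $f$ does not vanish identically on it, for otherwise $z$ would as well. On this component $z$ is locally constant along the fibers of $f$, and the Milnor fiber of $f$ there has finitely many components. So $z$ satisfies a monic equation over $\mathbf C\{f\}$.

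It follows that the critical values of $\Phi$ form a curve germ $\Delta$ not containing the axis $t=0$, or else are just the origin. After adding a generic multiple of $f$ to $z$, no branch of $\Delta$ is tangent to the axis $z=0$. We say that $z$ is then *general*.

For general $z$, the hypersurface $V(z)$ has at most an isolated singularity, and the singular locus of $f|V(z)$ is $\Sigma$. On each branch of $\Delta$ we have $t^q/z^p\to c\in\mathbf C^*$, with $p\ge q\geq1$ coprime. If $z$ is a coordinate then $p>q$, because on the critical set $df=\lambda\,dz$ with $\lambda\to0$.

Let $(p_j,q_j,c_j)$ be the distinct triples which come from $\Delta$ or belong to $R(0)$. For small $\eta>0$ define the *horns*
$$H_j=\{(z,t):zt\ne0,\ |t^{q_j}/z^{p_j}-c_j|\le\eta\}.$$
They are disjoint near the origin. With $\eta$ fixed, choose a small ball $B$ about $0\in\mathbf C^{n+1}$, with boundary sphere $S$.

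**Lemma (3.2)** *Near the origin of the target, every nonzero critical value of $\Phi|B$ or of $\Phi|S$ lies in the interior of a horn $H_j$. At a corresponding critical point, every real covector annihilating the image of the differential is the real part of a complex multiple of $dt/t-\lambda\,dz/z$, with $\lambda$ close to $p_j/q_j$.*

**Proof.** For $\Phi|B$, the annihilating covectors are conormal to $\Delta$. This is clear at generic points of the critical set, and follows elsewhere by continuity. Both assertions follow in this case.

The sphere $S$ is transverse to $U$ and to $\Phi^{-1}(0)-\Sigma$. So critical points of $\Phi|S$ whose values tend to $0$ accumulate only on the compact set $S\cap\Sigma$.

At such a critical point, an annihilating covector gives a relation
$$a\,df+a'\,dz=\kappa\,\partial\|x\|^2 .$$
The $dy$-part of $\partial\|x\|^2$ is bounded away from zero. Hence $a\ne0$, and we normalize $a=1$. Comparing components gives $\kappa=O(|\partial_yg|)$ and $|\partial_sg|+|w|=O(|\kappa|)$. By $(*)$ we get $\kappa=O(|g|)$, and therefore $\kappa=O(|f|)$.

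So these critical points form almost polar sequences. Since $B$ is small, $R(y)$ is within $\eta/2$ of $R(0)$ for all $y\in S\cap\Sigma$. Lemma 3.1 now gives the first assertion.

Dividing the relation by $f$, we see that $df/f-\lambda\,dz/z$ is bounded, where $\lambda=-a'z/f$. Along a real analytic arc of critical points tending to $S\cap\Sigma$, it follows that $\lambda$ tends to $\operatorname{ord}f/\operatorname{ord}z=p_j/q_j$. The curve selection lemma gives the second assertion. ∎

**Theorem (3.3)** *Let $z$ be transverse and general. Then $b(f)\ge\mu(z)$. If $b(f)=0$, then $V(z)$ is smooth and $b(f|V(z))=0$.*

**Proof.** All preimages are taken in $B$. We work in a small bidisk $|z|,|t|\le r$ on which Lemma 3.2 holds.

Fix a horn and drop its index. For a small point $(z_0,t_0)\ne0$ of the curve $t^q=cz^p$, and for $\sigma\in[0,1]$, consider the disk
$$D=\big\{(z_0u^{-\sigma/k},\,t_0u^{(1-\sigma)/k}):|cu-c|\le\eta\big\},\qquad k=p\sigma+q(1-\sigma).$$
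On it $t^q/z^p=cu$, so it is a cross section of the horn. The form $dt/t-\lambda\,dz/z$ restricts to $(1-\sigma+\lambda\sigma)\,du/(ku)$, which is nonzero for $\lambda$ near $p/q$. By Lemma 3.2, both $\Phi|B$ and $\Phi|S$ are transverse to $D$, and they are submersions over $\partial D$.

These disks form a connected family. By Ehresmann's theorem for manifolds with corners, the number
$$\ell=\dim H_n\big(\Phi^{-1}(D),\Phi^{-1}(\text{a point of }\partial D)\big)$$
is the same for all of them. Call it $\ell_j$ for the horn $H_j$.

Choose a point $(\delta',\delta)$ outside the horns, with $0<|\delta|,|\delta'|\ll r$. Let $M$ be its preimage, and put
$$F'=\Phi^{-1}\{t=\delta,\ |z|\le r\},\qquad F''=\Phi^{-1}\{z=\delta',\ |t|\le r\}.$$
The line $t=\delta$ meets $H_j$ in $p_j$ disks with $\sigma=1$. The line $z=\delta'$ meets it in $q_j$ disks with $\sigma=0$. Off these disks $\Phi$ is a fibration. Excision therefore gives
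$$\dim H_n(F',M)=\sum p_j\ell_j,\qquad \dim H_n(F'',M)=\sum q_j\ell_j .$$
The point $(0,\delta)$ also lies outside the horns. So $M$ is diffeomorphic to the Milnor fiber of $f|V(z)$, and in particular $H_n(M)=0$.

The set $B\cap V(z)\cap\{|f|\le r\}$ retracts onto the cone $B\cap\Phi^{-1}(0)$, so it is contractible. Off the origin it is a manifold with corners, cut out transversally. So $F''$ is obtained from it by replacing a conical neighborhood of $0$ with the Milnor fiber of $z$. It follows that $H_{n-1}(F'')=0$ and $\dim H_n(F'')=\mu(z)$. The exact sequence of $(F'',M)$ gives
$$\sum q_j\ell_j=\mu(z)+\dim H_{n-1}(M).$$

The interior of $F'$ is a Runge domain in the open Milnor fiber of $f$, which is a Stein manifold of dimension $n$. The $n$-th homology of such a domain injects into that of the manifold [1]. The exact sequence of $(F',M)$ now gives
$$b(f)\ \ge\ \sum p_j\ell_j-\dim H_{n-1}(M)\ =\ \mu(z)+\sum(p_j-q_j)\ell_j .$$

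This proves the inequality. If $b(f)=0$, then $\mu(z)=0$, so $z$ is a coordinate and $p_j>q_j$ for every $j$. Hence every $\ell_j$ is zero, and so is $H_{n-1}(M)$. ∎

## 4. Singular loci of dimension $d$

To apply Theorem 3.3 we need functions which are transverse along the whole of $U$. We obtain them from the free modules of Theorem 1.2.

We begin with a reduced plane curve germ $g(x,s)$ of multiplicity $m\ge3$. Let $\mathfrak m$ be the maximal ideal. For a divisorial valuation $v$ centered at the origin, let $a(v)$ be its log discrepancy. By (c), for $\beta\le1$,
$$V^\beta(g)=\{\varphi: v(\varphi)+a(v)\ge\beta\,v(g)\ \text{ for all }v\}.$$
It is enough to test the exceptional divisors of the minimal embedded resolution. Strict inequalities on these divisors define $V^{>\beta}(g)$. In particular $\mathfrak mV^\beta\subset V^{>\beta}$.

Let $\beta_1\le\beta_2$ be the jumps of the induced filtration on $\mathfrak m/\mathfrak m^2$. Then $V^{\beta_1}=\mathfrak m$, and the order valuation shows that $\beta_2\le3/m\le1$. Both numbers are invariants of the equisingularity class, because the possible orders of a smooth germ along the exceptional divisors are.

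A smooth germ which is not tangent to $g$ has the same orders as a generic line. So if $\beta_1<\beta_2$, the linear parts of the elements of $V^{\beta_2}$ define a tangent line of $g$.

**Lemma (4.1)** *Suppose $\beta\le1$, $V^\beta(g)=(s,x^j)$ with $j\ge1$, and $V^{>\beta}(g)=\mathfrak mV^\beta(g)$. Give $x$ and $s$ the weights $1$ and $j$. Then the divisor of this weighted order occurs in the minimal embedded resolution, and the initial form of $g$ involves $s$.*

**Proof.** Since $x^j\notin V^{>\beta}$, some exceptional divisor $v$ satisfies $jv(x)+a(v)=\beta v(g)$. Since $s\in V^\beta$, we get $v(s)\ge jv(x)$. So $v$ lies over the first $j$ infinitely near points of the line $s=0$. This proves the first assertion.

Suppose the initial form is a multiple of $x^N$. Then $v(g)=Nv(x)$. As $a(v)\ge v(x)+v(s)\ge(j+1)v(x)$, we get $\beta N\ge2j+1$. On the other hand, test $s$ on the monomial valuation with weights $1$ and $j-\epsilon$, for small rational $\epsilon>0$. This gives $\beta N\le2j+1-2\epsilon$, a contradiction. ∎

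Taking $j=1$, we see that $g$ has at least two tangent lines when $\beta_1=\beta_2$.

Now suppose that $f$ has constant vanishing cycles, that $U$ is smooth, and that the transversal corank is at most 2 on $U$. A $\mu$-constant family of plane curves is equisingular [18]. So by Lemma 1.1 the corank is constant, and
$$K=\ker(\operatorname{Hess}f)/TU$$
is a vector bundle on $U$.

When $K$ has rank 2, we have locally $f=g(y,x,s)+w_1^2+\dots+w_e^2$, with $g$ equisingular of multiplicity $m\geq3$. Put $W^\beta=V^{\beta+e/2}(f)$. For $\beta\le1$, fact (d) gives $W^\beta=(w)+V^\beta(g)$, and likewise for $W^{>\beta}$. The ideals of $g$ are computed on a simultaneous resolution. By local vanishing [6, Theorem 9.4.1], they commute with restriction to the curves $y=\text{const}$.

By Theorem 1.2, *the modules $W^\beta/W^{>\beta}$ with $\beta\le1$ are free on all of $\Sigma$.*

**Lemma (4.2)** *Suppose $W^\beta=(w,s,x^j)$ locally on $U$. Give $y,x,s$ the weights $0,1,j$, and suppose that the weight $N$ of $g$ exceeds $2j$. Then the initial form of $g$ is independent of the choice of such a normal form.*

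**Proof.** Give $w$ the weight $N/2$, and let $(y',x',s',w')$ and $g'$ be another choice. The initial forms of $x',s'$ generate the same graded subring $\mathcal O_U[x,s]$. So the weight $N'$ of $g'$ is the same in both coordinate systems.

The $w'_i$ lie in $J(f)$, and the derivatives of $g$ have weight at least $N-j>N/2$. So the $w_i'$ have weight at least $N/2$, and their parts of that weight are linear in $w$. Comparing the two expressions for $f$ gives $N'\ge N$, and by symmetry $N'=N$.

The two weight filtrations therefore agree. Setting $w=0$ in the initial form of $f$ gives the initial forms of both $g$ and $g'$. ∎

**Proposition (4.3)** *Under these hypotheses, there are functions in $I$ whose differentials give a basis of $K^*$ at every point of $U$ near $0$. If $K\ne0$, some linear combination of them is transverse.*

**Proof.** Suppose $K$ has rank 1. Locally $f$ is a unit times $x^k$, plus $e$ squares, with $k\ge3$. By (c) and (d), the free module $G^{2/k+e/2}$ is locally $(x,w)/(x^2,w)$. Lift a generator to a function $z_1\in I$. We may assume $e\ge1$, as we shall in the application, by adding the square of a new variable to $f$. Then $z_1$ is transverse, with one of the $w_i$ in the role of $s$.

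Suppose $K$ has rank 2. If $\beta_1=\beta_2$, the free module $W^{\beta_1}/W^{>\beta_1}$ restricts to $K^*$, and we lift a basis to functions $z_1,z_2$.

If $\beta_1<\beta_2$, choose local coordinates with $W^{\beta_2}=(w,s,x^j)$, where $j\ge2$. Then $W^{\beta_1}/W^{>\beta_1}$ has rank 1 and is locally generated by $x$. Lift a generator to $z_1$. The free module $G=W^{\beta_2}/W^{>\beta_2}$ is locally generated by $s$ and $x^j$. If it has rank 1, lift a generator to $z_2$.

If $G$ has rank 2, Lemma 4.1 applies to each curve of the family. The initial form of $g$ is
$$a_k(y)\,x^{N-jk}s^k+a_{k-1}(y)\,x^{N-jk+j}s^{k-1}+\cdots,\qquad k\ge1 .$$
The numbers $N$ and $k$ are read off from a divisor of the simultaneous resolution. So they are the same for all $y$, and $a_k$ is nowhere zero. Since $\partial_sg\in J(f)\subset W^{>\beta_2}$, its weight $N-j$ exceeds $j$. Thus Lemma 4.2 applies. The line in $G$ spanned by
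$$s+\frac{a_{k-1}}{k\,a_k}\,x^j$$
is therefore well defined on all of $U$, as is the complementary line spanned by $x^j$.

The projection onto the first line is an idempotent of $G|U$. By normality it extends to an idempotent of $G$. Its image is free of rank 1, and we lift a generator to $z_2$.

In every case $dz_1,dz_2$ trivialize $K^*$. It remains to avoid the tangent lines of $g$. By Lemma 4.2 with $j=1$, they form a finite covering of $U$ inside $U\times\mathbf P^1$.

If there is only one tangent line, then $\beta_1<\beta_2$ and that line is $dz_2=0$. So $z_1$ is transverse.

If there are several, consider the $2\times2$ matrices of projection onto one tangent line along another. The symmetric functions of their entries extend holomorphically to $0$. So these matrices have finitely many limits as $y\to0$, and each limit is an idempotent of rank 1. The tangent lines therefore have finitely many limiting positions, and a generic combination of $z_1,z_2$ is transverse near $0$. ∎

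**Theorem (4.4)** *If $f$ has constant vanishing cycles, and transversal corank at most $2$ at the smooth points of $\Sigma$, then $\Sigma$ is smooth.*

**Proof.** Suppose not. By Theorem 1.2, the singular set of $\Sigma$ has codimension at least 2. Restrict $f$ to a generic linear slice of complementary dimension through a generic point of this set.

The slice is transverse to a Whitney stratification adapted to $f$. So the new sheaf of vanishing cycles is the restriction of the old one, and the transversal types are unchanged. The multiplicity of $\Sigma$ at the chosen point is also unchanged. We may therefore assume that $d\ge2$ and that $0$ is the only singular point of $\Sigma$.

Add the square of a new variable to $f$. We have $b(f)=0$, because $P=\mathbf Q_\Sigma^\mu[d]$.

Suppose the corank is 2. By Proposition 4.3 we can choose $z_1,z_2$ trivializing $K^*$, with $z_1$ transverse and general. By Theorem 3.3, $V(z_1)$ is smooth, and $f_1=f|V(z_1)$ has singular locus $\Sigma$ and $b(f_1)=0$.

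Along $U$, the function $f_1$ is a unit times $s^m$ plus a nonempty sum of squares. The restriction of $z_2$ is transverse for $f_1$. Make it general and apply Theorem 3.3 again. We obtain a function $f_2$ on a smooth germ, with singular locus $\Sigma$, of type $A(d)$ along $U$, and with $b(f_2)=0$.

If the corank is 1, a single cut produces such a function. If it is 0, then $f$ itself is one.

By Lemma 1.1 and Theorem 1.2, $\Sigma$ satisfies the hypotheses of Proposition 2.3. So this function has type $A(d)$ at $0$, and $\Sigma$ is smooth. This is a contradiction. ∎

Combining the theorem with Lemma 2.2 gives a qualitative form of Zaharia's result for singular loci which need not be complete intersections.

**Corollary (4.5)** *Suppose $\Sigma$ is a rational homology manifold of dimension $d\ge2$ whose singular set is exactly $\{0\}$. Suppose the vanishing cycles form a trivial local system on $U$, and the transversal corank is at most $2$. Then $b(f)>0$.*

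**Remark (4.6)** Sampaio [15, Theorem 4.5] has shown that the corank is constant in $\mu$-constant families. So in Theorem 4.4 it suffices to check the corank at one smooth point of $\Sigma$.

Sections 1 and 2 do not use the bound on the corank. It is used to find a hypersurface for which the transversal Jacobian Newton polygon is constant along $U$. In three or more variables, the Milnor number of a generic hyperplane section can jump in a $\mu$-constant family, as in the example of Briançon and Speder discussed in [4]. The numbers $c$ of Lemma 3.1 can then tend to $0$ or $\infty$, and the critical values of $\Phi|S$ need not lie in thin horns.

## 5. Conditions $A_f$ and $W_f$

Once $\Sigma$ is known to be smooth, the theory of families of isolated singularities applies.

**Corollary (5.1)** *Suppose $f$ has transversal corank at most $2$ at the smooth points of $\Sigma$. Then the following are equivalent:*

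*1) $f$ has constant vanishing cycles.*

*2) $\Sigma$ is smooth and the pair $(\mathbf C^{n+1}-\Sigma,\Sigma)$ satisfies $A_f$.*

*3) $\Sigma$ is smooth and the pair $(\mathbf C^{n+1}-\Sigma,\Sigma)$ satisfies $W_f$.*

*4) $f$ is topologically right equivalent to a function which is independent of $d$ of the variables and has an isolated singularity in the others.*

**Proof.** Assume 1). By Theorem 4.4 and Lemma 1.1, $f$ is an equisingular family of plane curves, up to squares. The sectional Milnor numbers of its members are $\mu,m-1,1,\dots,1$, so they are constant. By Teissier [18], this gives 3).

Condition $W_f$ implies both $A_f$ and topological triviality, so 3) implies 2) and 4). That 2) implies 1) is part of the description of $\mu$-constant families in [8] and [9]. Finally, 4) implies 1) because the sheaf of vanishing cycles, whose support is $\Sigma$, is preserved by topological right equivalence. ∎

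After Corollary 4.8 of [4], Gaffney asks whether an $A_F$ stratification implies the triviality of the Milnor fibrations. The next example shows that this fails for general stratifications. It has $D_\infty$ points off the parameter axis, so it lies outside the hypotheses of his Theorem 4.5. It does not concern his strong form of the condition.

**Example (5.2)** Let
$$F=y_1z_1^2+y_2z_2^2+t^2(z_1+z_2)^2,$$
viewed as a family of functions $f_t$, and let $Y$ be the $t$-axis. The singular locus of $F$ is $\Sigma=\{z_1=z_2=0\}$.

Put $a=y_1+t^2$ and $b=y_2+t^2$. The quadratic form in $z$ degenerates on $D=\{ab=t^4\}\subset\Sigma$. This surface contains $Y$ and is smooth off the origin. Take as strata
$$\mathbf C^5-\Sigma,\qquad\Sigma-D,\qquad D-Y,\qquad Y.$$

Along $\Sigma-D$, $F$ has type $A(3)$. At a point of $D-\{0\}$ it has the normal form $u^2+xv^2$, with $D=\{x=u=v=0\}$. So $A_F$ holds for all pairs of strata away from the origin.

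At the origin, $A_F$ holds for the open stratum over $Y$, because
$$|\partial_tF|\le C|t|\big(|\partial_{y_1}F|+|\partial_{y_2}F|\big).$$
It is trivial for $\Sigma-D$ over $Y$. For $D-Y$ over $Y$, note that
$$d(ab-t^4)=b\,dy_1+a\,dy_2+2t(a+b-2t^2)\,dt .$$
On $D$ we have $|t|^2\le\max(|a|,|b|)$, so the coefficient of $dt$ is negligible compared with the other two. Hence we have an $A_F$ stratification.

The Milnor fiber of $f_0$ is an affine line bundle over $\mathbf C^2-\{0\}$, so it has the homotopy type of $S^3$. For $t\ne0$, the germ of $f_t$ at the origin has the normal form $u^2+xv^2$, and its Milnor fiber has the homotopy type of $S^2$. The multiplicity also changes, from 3 to 2.
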